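\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\AW}{\mathscr{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Sec}{\mathsf{Sec}}
\newcommand{\pr}{\mathsf{pr}}
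\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Good}{\mathrm{Mod}^{\mathrm{good}}_F}
\newcommand{\mmod}{\text{-}\mathrm{mod}}
\newcommand{\git}{/\!\!/}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On Abelian Localization for Hypertoric and Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We sharpen the localization theorem of Bellamy and Kuwabara to a necessary and sufficient criterion, and extend it from tori to a class of reductive groups that includes all quivers with flat moment map. For quiver varieties the condition for exactness is given in closed form in terms of roots. As an application, we prove Etingof's conjecture on the aspherical locus of the symplectic reflection algebras associated to wreath products, including types $D$ and $E$.
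\end{abstract}

\maketitle

\section{Introduction}

Kashiwara and Rouquier \cite{KR} showed that the Beilinson--Bernstein theorem \cite{BB} has analogues in which the cotangent bundle of the flag variety is replaced by a Hamiltonian reduction. Let a reductive group $G$ act on a vector space $V$, with moment map $\mu$ on $T^*V$. A character $\theta$ in a G.I.T. chamber $C$ defines a reduction $Y_\theta$. A character $\lambda$ of the Lie algebra of $G$ defines both a sheaf of $W$-algebras $\AW_\lambda$ on $Y_\theta$ and a quantum Hamiltonian reduction $\U_\lambda$. Their modules are related by adjoint functors
$$
\Loc:\U_\lambda\mmod\longrightarrow\Good(\AW_\lambda),\qquad
\Sec:\Good(\AW_\lambda)\longrightarrow\U_\lambda\mmod .
$$
Bellamy and Kuwabara \cite{BK} studied the case where $G$ is a torus, so that $Y_\theta$ is a hypertoric variety. Assuming that the rational part of the parameter lies in the open chamber $C$, they proved that $\Sec$ is exact, and that it is an equivalence after a large shift or when $\U_\lambda$ has finite global dimension. They conjectured that, for every parameter, finite global dimension is equivalent to localization holding for some chamber.

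Much has been learned since then. A lattice point condition for hypertoric varieties appears in \cite{BLPW}, and localization after a large shift holds for every conical symplectic resolution \cite{BPW}. For Hamiltonian reductions, McGerty and Nevins showed that derived localization is equivalent to finite global dimension \cite{MN1}. They also gave a sufficient condition for exactness \cite{MN2}, which is in general not necessary. Bezrukavnikov and Losev \cite{BL} conjectured a description by hyperplanes of the parameters where localization holds for a quiver variety, and Losev \cite{L5} proved it in finite and affine type $A$. For wreath products of types $D$ and $E$ he obtained exactness on the expected locus, leaving the equivalence open.

We work under the geometric hypotheses of \cite[\S 3]{BK} and one inequality on the weights of $V$; see (A1) and (A2) in \S\ref{sec:setup}. Both hold for all smooth hypertoric varieties and for all quivers with flat moment map, wild ones included. The parameter $\lambda$ is measured from the symmetrized quantum moment map, and $\pr(\lambda)$ denotes its rational part. The principal result is the following.

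\begin{thm}\label{thm:intro}
To each primitive normal vector $\alpha$ of a G.I.T. wall one can attach a set $S_\alpha\subset\Q_{>0}$, independent of $C$, such that the condition
\begin{equation}\tag{D}
\pair{\alpha}{\lambda}\notin S_\alpha\quad\text{for all $\alpha$ that are negative on $C$}
\end{equation}
has the following properties.
\begin{enumerate}[(i)]
\item If \textup{(D)} holds, for instance if $\pr(\lambda)\in\overline C$, then $\Sec$ is exact and $\Loc$ is fully faithful. In that case they are equivalences if and only if $\U_\lambda$ has finite global dimension.
\item If $\mu^{-1}(0)$ is irreducible, then $\Sec$ is exact only if \textup{(D)} holds.
\item For a hypertoric variety one may take $S_\alpha=\frac12 n_\alpha+\N$, where $n_\alpha$ is the number of weights of $V$ not annihilated by $\alpha$.
\item For a quiver variety with Crawley-Boevey dimension vector $v$, condition \textup{(D)} says that
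$$
\lambda\cdot b\notin-\tfrac12(b,b')+\N
$$
for every decomposition $v=b+b'$ into two positive roots with $\theta\cdot b<0$.
\end{enumerate}
\end{thm}

Since the closed chambers cover all rational parameters, the conjecture of Bellamy and Kuwabara follows, for tori and beyond.

\begin{cor}\label{cor:BK}
For any $\lambda$, the algebra $\U_\lambda$ has finite global dimension if and only if $\Loc$ is an equivalence for some chamber.
\end{cor}

The last part of \cite{BK} concerns the rational Cherednik algebras of cyclic groups. These are the first members of the family of symplectic reflection algebras $H_{c,k}(\Gamma_n)$, where $\Gamma_n=S_n\ltimes\Gamma^n$ and $\Gamma\subset SL_2(\C)$ is finite. A parameter is \emph{aspherical} if the averaging idempotent $e$ generates a proper ideal. Etingof \cite[Conjecture 5.3]{E} proposed an explicit list of hyperplanes whose union should be the aspherical locus. He proved that these hyperplanes are aspherical. The full statement for cyclic $\Gamma$ is due to Dunkl and Griffeth \cite{DG}.

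\begin{thm}\label{thm:introSRA}
Etingof's conjecture holds for all $\Gamma$ and $n$. Away from his hyperplanes, $\Loc(e\cdot-)$ is an equivalence $H_{c,k}(\Gamma_n)\mmod\to\Good(\AW_\lambda)$, where $\lambda$ is the corresponding parameter and $C$ is any chamber satisfying \textup{(D)}.
\end{thm}

The proofs add two ideas to the vanishing theorem of \cite{MN2} and the slice technique of \cite{L1,BL}. The first is that, for a simple equivariant $D$-module with a non-zero semi-invariant, the stability conditions for which it is not unstable form a \emph{convex} cone. This forces exactness to fail along whole hyperplanes. The second is that faithfulness of $\Sec$ can be tested by the determinant of a map on zeroth Hochschild homology. A reduction to codimension one is also the strategy of \cite{L5}, where it is carried out with category $\mathcal O$ and needs a torus action with finitely many fixed points. We use instead the computation of Poisson traces by Etingof and Schedler \cite{ES}. We do not determine the locus of infinite global dimension for a general quiver.

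The paper is arranged as follows. Section 2 fixes notation and states the results of McGerty and Nevins. Parts (i) and (ii) of Theorem \ref{thm:intro} are proved in section 3. Section 4 treats hypertoric varieties, for which we also list the parameters where $\Sec$ is an equivalence. Quiver varieties occupy section 5, and Theorem \ref{thm:introSRA} is proved in section 6.

\subsection{Convention}
The ground field is $\C$ and $\N=\{0,1,2,\dots\}$. A \emph{large multiple} of a character $\theta$ is a character $k\theta$ with $k>0$ sufficiently divisible. We often use that an irreducible complex variety is not a countable union of proper closed subsets.

\section{Quantum Hamiltonian reduction}

\subsection{The geometric setup}\label{sec:setup}
Let $G$ be a connected reductive group with Lie algebra $\g$, let $V$ be a finite dimensional $G$-module, and let $\mu:T^*V\to\g^*$ be the quadratic moment map. Write $\X$ for the character lattice and $\p=\X\otimes\C\subset\g^*$. A fixed $\Q$-linear projection $\C\to\Q$ gives $\pr:\p\to\X_\Q$. The semi-invariants of weight $\psi\in\X$ in a $G$-module $N$ are denoted $N^\psi$. A point is $\theta$-semi-stable if some function of weight $k\theta$, $k>0$, does not vanish there. Put $Y_\theta=\mu^{-1}(0)\git_\theta G$.

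Fix a finite set $\cR=-\cR$ of primitive vectors in the lattice dual to $\X$, such that the semi-stable locus is constant on each chamber of the arrangement $\{\alpha^\perp\}_{\alpha\in\cR}$. Chambers are open. For a one-parameter subgroup $\beta$ of $G$, with weight spaces $V_m$ and $\g_m$, set
$$
\Delta(\beta)=\frac12\sum_{m\in\Z}|m|\,(\dim V_m-\dim\g_m).
$$
Our assumptions are:
\begin{enumerate}
\item[(A1)] The map $\mu$ is flat and $Y_0$ is a normal variety. For $\theta$ in any chamber, the semi-stable locus of $\mu^{-1}(0)$ is non-empty, $G$ acts freely on it, and $Y_\theta\to Y_0$ is birational.
\item[(A2)] $\Delta(\beta)>0$ for every non-trivial $\beta$.
\end{enumerate}
Under (A1) the variety $Y_0$ has a symplectic resolution, so it has finitely many symplectic leaves \cite[Theorem 2.3]{Ka}.

\subsection{Equivariant modules}
Let $\D=\D(V)$ be the Weyl algebra with its Bernstein filtration, and let $\Phi:\g\to\D$ send $\xi$ to the symmetrization of $\mu^*(\xi)$. The pair $(\D,\Phi)$ depends only on the symplectic $G$-module $T^*V$. For an affine subspace $E\subset\p$, define
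$$
\LL_E=\D\big/\D\{\Phi(\xi)-\xi(E)\ :\ \xi\in\g\text{ is constant on }E\},\qquad \U_E=\LL_E^G .
$$
Then $\U_E$ is a Noetherian $\C[E]$-algebra whose fibre at $\lambda\in E$ is $\U_\lambda$.

Let $\cC_\lambda$ be the category of finitely generated $\D$-modules on which $\Phi-\lambda$ integrates to a rational action of $G$. It depends only on $\lambda+\X$, and it is closed under subquotients. For $\nu\in\lambda+\X$ the functor
$$
M\longmapsto M[\nu]:=\{m\in M:\Phi(\xi)m=\nu(\xi)m\ \text{ for all }\xi\in\g\}=\Hom_\D(\LL_\nu,M)
$$
is exact on $\cC_\lambda$. We call $M$ \emph{$\theta$-unstable} if its characteristic variety $\Ch(M)\subset\mu^{-1}(0)$ contains no $\theta$-semi-stable point.

\begin{defn}
The parameter $\lambda$ is \emph{$\theta$-dominant} if $M[\lambda]=0$ for every $\theta$-unstable $M\in\cC_\lambda$.
\end{defn}

Fix a Weyl group invariant rational inner product on the cocharacters of a maximal torus. Each $\theta$-unstable point of $T^*V$ then has an optimal destabilizing one-parameter subgroup in the sense of Kempf. We call these the Kirwan--Ness subgroups, and choose their signs so that $\pair\beta\theta<0$. The next result uses neither (A1) nor (A2).

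\begin{thm}[{\cite[Theorems 1.1 and 1.2]{MN2}}]\label{thm:MN2}
If $\lambda$ is not $\theta$-dominant, then $\pair\beta\lambda\in\Delta(\beta)+\N$ for some Kirwan--Ness subgroup $\beta$.
\end{thm}

To compare sign conventions, take $G=\C^\times$ and let the coordinate $x$ on $V=\C$ have weight $1$. Then $M=\C[x]$ is unstable for $\theta<0$, and $M[\nu]\ne0$ exactly when $\nu\in\frac12+\N$.

\subsection{The sheaf of $W$-algebras}\label{sec:sheaf}
Assume (A1) and let $\theta$ lie in a chamber. Microlocalizing $\LL_\lambda$ over the semi-stable locus and taking invariants gives the sheaf $\AW_\lambda$ on $Y_\theta$. As usual (see \cite[\S4]{BPW} and \cite[\S2]{BL}), we identify the category $\Good(\AW_\lambda)$ of \cite{KR,BK} with the category of coherent modules over the corresponding filtered sheaf in the conical Zariski topology. We need the following facts.
\begin{enumerate}[(F1)]
\item The natural map $\U_\lambda\to\operatorname{End}(\AW_\lambda)^{\mathrm{opp}}$ is an isomorphism \cite[\S3]{BK}. Thus $\Sec=\Hom(\AW_\lambda,-)$ has the left adjoint $\Loc=\AW_\lambda\otimes_{\U_\lambda}-$.
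\item Microlocalization followed by invariants is an exact functor $\pi:\cC_\lambda\to\Good(\AW_\lambda)$ with $\pi(\LL_\lambda)=\AW_\lambda$. It identifies the target with the quotient of $\cC_\lambda$ by the $\theta$-unstable modules (\cite[\S5]{BPW}, \cite[\S2]{BL}).
\item The derived functor of $\Sec$ is an equivalence of bounded derived categories if and only if $\U_\lambda$ has finite global dimension \cite[Theorem 1.1]{MN1}.
\end{enumerate}

\subsection{Shifting}
For $\psi\in\X$, the image of $\D^{-\psi}\D^{\psi}$ in $\U_E$ is a two-sided ideal. Let $\B_{E,\psi}$ be the quotient algebra and put
$$
Z(\psi)=\{\lambda\in\p:\B_{\lambda,\psi}\ne0\}.
$$
The relation written $\lambda\leftarrow\lambda+\psi$ in \cite{MVdB,BK} is $\lambda\notin Z(\psi)$. Adding a trivial summand to $V$ does not change $Z(\psi)$. If $(G,V)$ is a product and $\lambda\in Z(\psi)$, then the same is true for one of the factors.

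\begin{lem}\label{lem:shift}
Let $\theta,\psi,\psi'\in\X$.
\begin{enumerate}[(i)]
\item We have $\lambda\in Z(\psi)$ if and only if $M[\lambda]\ne0=M[\lambda+\psi]$ for some $M\in\cC_\lambda$, which may be taken simple. Hence $Z(\psi+\psi')\subset Z(\psi)\cup(Z(\psi')-\psi)$.
\item If $k$ is sufficiently divisible, then no point of $Z(k\theta)$ is $\theta$-dominant. If $\lambda$ is not $\theta$-dominant, then $\lambda\in Z(k\theta)$ for $k\gg0$.
\item Assume \textup{(A1)}, and let $\theta$ lie in a chamber. If $M\in\cC_\lambda$ is not $\theta$-unstable, then $M[\lambda+\psi+k\theta]$ and $\C[\Ch(M)]^{\psi+k\theta}$ are non-zero for $k\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $u$ be the generator of $\LL_\lambda$. The largest quotient $M$ of $\LL_\lambda$ with $M[\lambda+\psi]=0$ is $\LL_\lambda/\D\D^\psi u$, and for this module $M[\lambda]=\B_{\lambda,\psi}$. The image of $u$ is non-zero in every simple quotient.

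(ii) For divisible $k$ the functions of weight $k\theta$ cut out the unstable locus, so $\LL_\lambda/\D\D^{k\theta}u$ is unstable. Conversely, let $M$ be unstable, with an invariant good filtration. Then $\bigoplus_{k\ge0}(\gr M)^{k\theta}$ is a finitely generated module over $\bigoplus_{k\ge0}\C[T^*V]^{k\theta}$ on which elements of positive degree act nilpotently. So $M[\lambda+k\theta]=0$ for $k\gg0$.

(iii) Since the action is free, the twists of $\gr M$ and $\C[\Ch(M)]$ by $\psi$ descend to non-zero coherent sheaves on $Y_\theta$. The claim follows because $\theta$ defines an ample line bundle.
\end{proof}

\section{$W$-affinity}

Throughout this section we assume (A1) and (A2).

\subsection{The main result}
The following theorem contains parts (i) and (ii) of Theorem \ref{thm:intro}.

\begin{thm}\label{thm:main}
There are sets $S_\alpha\subset\Q_{>0}$, $\alpha\in\cR$, such that the following hold for every chamber $C$, every $\theta\in C\cap\X$ and every $\lambda\in\p$.
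\begin{enumerate}[(i)]
\item The parameter $\lambda$ is $\theta$-dominant if and only if it satisfies \textup{(D)}. In particular, it is $\theta$-dominant when $\pr(\lambda)\in\overline C$.
\item If $\lambda$ is $\theta$-dominant, then $\Sec$ is exact, $\Sec\circ\Loc\simeq\mathrm{id}$, and the following are equivalent:
\begin{enumerate}[(a)]
\item $\Sec$ is an equivalence;
\item $\U_\lambda$ has finite global dimension;
\item $\lambda+\psi\notin Z(-\psi)$ for all $\psi\in\X$ such that $\lambda+\psi$ is $\theta$-dominant;
\item $\lambda+k\theta\notin Z(-k\theta)$ for infinitely many $k>0$.
\end{enumerate}
\item If $\mu^{-1}(0)$ is irreducible and $\Sec$ is exact, then $\lambda$ is $\theta$-dominant.
\end{enumerate}
\end{thm}

Corollary \ref{cor:BK} follows from (i), (ii) and (F3). For $M\in\cC_\lambda$, put
$$
\Sigma(M)=\{\nu:M[\nu]\ne0\},\qquad K(M)=\{\theta\in\X_\Q:M\text{ is not $\theta$-unstable}\}.
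$$
The theorem rests on the next proposition, which is proved in \S\ref{sec:cone}.

\begin{prop}\label{prop:cone}
Let $M\in\cC_\lambda$ be simple and let $\nu\in\Sigma(M)$.
\begin{enumerate}[(i)]
\item The set $K(M)$ is a convex polyhedral cone with $\pr(\nu)$ in its interior. The primitive inward normals to its facets belong to $\cR$.
\item Let $\alpha$ be such a normal. Then the complex hyperplane $\nu+\alpha^\perp$ lies in $Z(\psi)$ whenever $\pair\alpha\psi\ll0$, and $\pair\alpha\nu\in\Q_{>0}$.
\item If $K(M)=\X_\Q$, then $\Sigma(M)=\nu+\X$.
\end{enumerate}
\end{prop}

We define $S_\alpha$ to be the set of all numbers $\pair\alpha\nu$, where $\nu\in\Sigma(M)$ and $M$ runs over the simple objects, in all the categories $\cC_\lambda$, for which $\alpha$ is the inward normal to a facet of $K(M)$.

\subsection{Lines of parameters}
Let $\zeta\in\p$ and $E=\lambda+\C\zeta$. The algebra $\gr\B_{E,\psi}$ is a graded Poisson quotient of $\C[\mu^{-1}(\C\zeta)]^G$. We write $\cV(\B_{E,\psi})$ for its spectrum. The following lemma is a case of Losev's results on supports of Harish-Chandra bimodules \cite[\S2]{L3}. We give a direct proof.

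\begin{lem}\label{lem:line}
For $\zeta\ne0$ the following are equivalent:
\begin{enumerate}[(a)]
\item $E\cap Z(\psi)$ is infinite;
\item $E\subset Z(\psi)$;
\item $\cV(\B_{E,\psi})$ has a point lying over $\zeta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $N$ be a finitely generated Poisson module over $\C[Y_0]$. Call $n\in N$ central if $\{f,n\}=0$ for all $f$. We claim that the central elements form a finite dimensional space. A maximal associated prime $\mathfrak q$ of $N$ is Poisson, and the elements that it annihilates form a non-zero Poisson submodule which is torsion-free over $\C[Y_0]/\mathfrak q$. By Noetherian induction we may assume that this submodule is $N$. Take a shortest relation $\sum f_in_i=0$ among given central elements, with coefficients in the fraction field and $f_1=1$. Applying $\{f,-\}$ shows that every $f_i$ is Poisson central. It is then constant, because the variety of $\mathfrak q$ has a dense leaf. So the dimension in question is at most the rank of $N$.

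Write $\B=\B_{E,\psi}$. Let $t$ be an affine coordinate on $E$ and let $\bar t$ be its class in degree two of $\gr\B$. The annihilator of $\bar t$ in $\gr\B$ is a Poisson module over $\C[Y_0]$. By the claim, the space $P$ of Poisson central elements of $\gr\B$ killed by $\bar t$ is finite dimensional.

If $\C[t]\to\B$ is not injective, then $E\cap Z(\psi)$ is finite and $\bar t$ is nilpotent, so all three statements fail. Suppose that it is injective. The symbols of the elements of $\C[t]$ span an infinite dimensional subspace of the Poisson centre of $\gr\B$. As $\dim P<\infty$, the element $\bar t$ is not nilpotent. This gives (c), since $\cV(\B)$ is conical.

Finally, suppose that $\nu\in E\setminus Z(\psi)$, and choose $t$ vanishing at $\nu$. Then $t\B=\B$, so $\C[t,t^{-1}]$ is a central subalgebra of $\B$. The filtration degrees of the elements $t^{-j}$ are unbounded. Whenever $\deg t^{-j}>\deg t^{-j+1}$, the symbol of $t^{-j}$ lies in $P$. This contradicts $\dim P<\infty$, so (b) holds.
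\end{proof}

\subsection{Proof of Proposition \ref{prop:cone}}\label{sec:cone}
Let $\Lambda$ be the set of $\psi\in\X$ with $\C[\Ch(M)]^\psi\ne0$, where $\Ch(M)$ has its reduced structure. Then $K(M)=\Q_{\ge0}\cdot\Lambda$.

Any non-zero $m\in M[\nu]$ generates $M$. For the resulting filtration, $\gr M$ is a $G$-equivariant quotient ring of $\C[T^*V]$ whose reduced ring is $\C[\Ch(M)]$. The ring $R=(\gr M)^{[G,G]}$ is finitely generated and $\X$-graded. Its set of weights is $\Sigma(M)-\nu$, and that of $R_{\mathrm{red}}$ is $\Lambda$. In particular $\nu+\Lambda\subset\Sigma(M)$, and this holds for every choice of $\nu\in\Sigma(M)$. Moreover, $R$ has a finite filtration whose subquotients are shifts of graded domains $R/\mathfrak q$, and the weights of these domains lie in $\Lambda$. Therefore
\begin{equation}\label{eq:sandwich}
\Sigma(M)+\Lambda\subset\Sigma(M)\subset F+\Lambda
\end{equation}
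for a finite set $F\subset\nu+\X$.

(i) The set $K(M)$ is a finite union of polyhedral cones, one for each minimal prime of $R$. In particular it is closed. If $\psi,\psi'\in\Lambda$, then \eqref{eq:sandwich} gives $\nu+k(\psi+\psi')\in F+\Lambda$ for all $k\ge0$. Dividing by $k$ and passing to the limit gives $\psi+\psi'\in K(M)$. So $K(M)$ is convex, and hence polyhedral.

The function $\Delta$ is linear on the cones of a rational fan, so (A2) gives $c>0$ with $\Delta(\beta)\ge c\|\beta\|$ for all $\beta$. If $\theta\notin K(M)$, then Theorem \ref{thm:MN2}, applied to an integral multiple of $\theta$, produces $\beta$ with
$$
\pair{\beta}{\pr(\nu)-\theta}>\Delta(\beta)\ge c\|\beta\|.
$$
This bounds the distance from $\theta$ to $\pr(\nu)$ from below, so $\pr(\nu)$ is an interior point. Each chamber is contained in $K(M)$ or is disjoint from it. Hence the facets lie in walls.

(ii) Choose a basis $\psi_1,\dots,\psi_r$ of $\alpha^\perp$ consisting of elements of $\Lambda$. By \eqref{eq:sandwich}, $\Sigma(M)$ contains $\nu+\sum\N\psi_i$, and $\alpha\ge-c'$ on $\Sigma(M)-\nu$ for some constant $c'$. If $\pair\alpha\psi<-c'$, then Lemma \ref{lem:shift}(i) gives $\nu+\sum\N\psi_i\subset Z(\psi)$. Applying Lemma \ref{lem:line} in the directions $\psi_1,\dots,\psi_r$ in turn, we obtain $\nu+\alpha^\perp\subset Z(\psi)$.

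Take $\theta$ with $\pair\alpha\theta<0$. By Lemma \ref{lem:shift}(ii), no point of $\nu+\alpha^\perp$ is $\theta$-dominant. By Theorem \ref{thm:MN2} this hyperplane is covered by countably many rational affine hyperplanes, so it is one of them. Thus $\pair\alpha\nu$ is rational. It equals $\pair{\alpha}{\pr(\nu)}$, which is positive by (i).

(iii) Choose $\theta$ in a chamber with $-\theta\in\Lambda$, and let $\psi\in\X$. By Lemma \ref{lem:shift}(iii), $\psi+k\theta\in\Lambda$ for some $k>0$. Now \eqref{eq:sandwich} gives $\nu+\psi\in\Sigma(M)$. \qed

\subsection{Proof of Theorem \ref{thm:main}}
(i) Suppose that $\lambda$ is not $\theta$-dominant. Passing to a simple quotient of a cyclic submodule, we find a simple $M$ with $\lambda\in\Sigma(M)$ and $\theta\notin K(M)$. By Proposition \ref{prop:cone}(i), some facet of $K(M)$ has an inward normal $\alpha$ with $\pair\alpha\theta<0$. Then $\pair\alpha\lambda\in S_\alpha$, so (D) fails. Conversely, Proposition \ref{prop:cone}(ii) shows that
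\begin{equation}\label{eq:hyperplane}
\pair\alpha\lambda\in S_\alpha\quad\Longrightarrow\quad\lambda+\alpha^\perp\subset Z(\psi)\ \text{ whenever }\pair\alpha\psi\ll0 .
\end{equation}
If (D) fails, then \eqref{eq:hyperplane} and Lemma \ref{lem:shift}(ii) show that $\lambda$ is not $\theta$-dominant.

(ii) The object $\LL_\lambda$ is projective in $\cC_\lambda$, and by dominance it has no non-zero map to an unstable module. The description of morphisms in a quotient category then gives $\Sec(\pi M)=M[\lambda]$. So $\Sec$ is exact. The unit $\mathrm{id}\to\Sec\circ\Loc$ is a morphism of right exact functors which is invertible on $\U_\lambda$, hence it is invertible. It follows that $\Sec$ is an equivalence if and only if it kills no non-zero object.

Statements (a) and (b) are equivalent by (F3). Assume (a), and let $\lambda+\psi$ be dominant. A module with $M[\lambda+\psi]\ne0$ is not unstable, so $M[\lambda]\ne0$. This is (c). Next, (c) implies (d), because $\pr(\lambda+k\theta)\in C$ for $k\gg0$. Finally, assume (d) and let $\pi M\ne0$. Lemma \ref{lem:shift}(iii) gives $M[\lambda+k\theta]\ne0$ for $k\gg0$, whence $M[\lambda]\ne0$. This proves (a).

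(iii) Let $\psi$ be a large multiple of $\theta$. We first show that the map
\begin{equation}\label{eq:lift}
\D^{-\psi}\longrightarrow\Hom(\AW_\lambda,\pi\LL_{\lambda+\psi})
\end{equation}
is surjective. The base change argument is modelled on the treatment of translation bimodules in \cite[\S6]{BPW} and \cite[\S5]{BL}.

Put $E=\lambda+\C\theta$ and $N=\mu^{-1}(\C\theta)$. Suppose that $\mu(x)=c\theta$ with $c\ne0$, and that $x$ has a limit $x_0$ under a one-parameter subgroup $\beta$. Then $c\pair\beta\theta=\pair{\beta}{\mu(x_0)}=0$, since $\beta$ fixes $x_0$. So $x$ is semi-stable by the Hilbert--Mumford criterion. The unstable locus of $N$ is therefore a proper closed subset of the irreducible fibre $\mu^{-1}(0)$, and has codimension at least two in $N$. As $N$ is a complete intersection, $\C[N^{ss}]=\C[N]$.

Let $t$ be a coordinate on $E$ vanishing at $\lambda+\psi$. By flatness, $\gr\LL_E=\C[N]$, and right multiplication by $t$ is a strict injection with cokernel $\LL_{\lambda+\psi}$. Microlocalize over $N^{ss}$ and take semi-invariants of weight $-\psi$. This gives an exact sequence of filtered sheaves on $N\git_\theta G$,
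$$
0\longrightarrow\mathscr B\xrightarrow{\ t\ }\mathscr B\longrightarrow\pi\LL_{\lambda+\psi}\longrightarrow0 .
$$
Since $H^0(\gr\mathscr B)=\C[N]^{-\psi}=\gr\LL_E^{-\psi}$, we have $H^0(\mathscr B)=\LL_E^{-\psi}$. Since $\gr\mathscr B$ is coherent and $N\git_\theta G$ is projective over $N\git G$, the right $\U_E$-module $H^1(\mathscr B)$ is finitely generated. The group $H^1(\pi\LL_{\lambda+\psi})$ classifies extensions of $\AW_\lambda$ by $\pi\LL_{\lambda+\psi}$. It vanishes, because exactness of $\Sec$ means that $\AW_\lambda$ is projective. So $t$ is a surjective endomorphism of the Noetherian module $H^1(\mathscr B)$, and is therefore injective. The long exact sequence now shows that \eqref{eq:lift} is surjective.

Choose $a_1,\dots,a_r\in\D^\psi$ whose symbols cut out the unstable locus. They define a map $\LL_{\lambda+\psi}^{\oplus r}\to\LL_\lambda$ with unstable cokernel, and $\pi$ turns it into a split epimorphism. By \eqref{eq:lift}, a splitting is given by elements $b_i\in\D^{-\psi}$. By (F1), $\sum b_ia_i=1$ in $\U_\lambda$. Thus $\lambda\notin Z(\psi)$ for all large multiples $\psi$, and $\lambda$ is $\theta$-dominant by Lemma \ref{lem:shift}(ii). \qed

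\begin{remark}
Irreducibility cannot be dropped from (iii). For $G=\C^\times$ acting on $V=\C$, the variety $Y_\theta$ is a point, so $\Sec$ is always exact, while non-dominant parameters exist.
\end{remark}

\section{Hypertoric varieties}

\subsection{}
Let $G$ be a torus, and let the coordinates $x_1,\dots,x_n$ on $V$ have weights $a_1,\dots,a_n$, the columns of a matrix $A$. As in \cite{BK}, we assume that $A$ is unimodular of full rank and that no coordinate vanishes identically on $\ker A$. By \cite[\S4]{BK}, (A1) holds, $\mu^{-1}(0)$ is irreducible, and we may take for $\cR$ the primitive vectors $\alpha$ such that $\alpha^\perp$ is spanned by columns of $A$. Condition (A2) is clear. Unimodularity gives $\pair{\alpha}{a_i}\in\{0,\pm1\}$, so $\Delta(\alpha)=\frac12n_\alpha$, and $n_\alpha\ge2$ by the assumption on $\ker A$. The parameter used in \cite{BK} is $\chi=\lambda-\frac12\sum a_i$.

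\begin{thm}\label{thm:hyper}
Let $\theta$ lie in the chamber $C$ and let $\lambda\in\p$.
\begin{enumerate}[(i)]
\item $\Sec$ is exact if and only if $\pair\alpha\lambda\notin\frac12n_\alpha+\N$ for all $\alpha\in\cR$ negative on $C$.
\item $\Sec$ is an equivalence if and only if $\pair\alpha\lambda\notin1-\frac12n_\alpha+\N$ for all $\alpha\in\cR$ negative on $C$.
\item $\U_\lambda$ has infinite global dimension if and only if, for some $\alpha\in\cR$, we have $\pair\alpha\lambda\in\frac12n_\alpha+\Z$ and $|\pair\alpha\lambda|<\frac12n_\alpha$.
\end{enumerate}
\end{thm}

Parts (ii) and (iii) have the form predicted in \cite{L5}, where it is suggested that the methods of that paper should also give them. We deduce the theorem from a formula for $Z(\psi)$, obtained by the weight space method of Musson and Van den Bergh \cite{MVdB}.

\begin{lem}\label{lem:hyperZ}
We have $\lambda\in Z(\psi)$ if and only if there is an $\alpha\in\cR$ with $\pair\alpha\lambda\in\frac12n_\alpha+\N$ and $\pair{\alpha}{\lambda+\psi}<\frac12n_\alpha$.
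\end{lem}

\begin{proof}
Put $h_i=x_i\partial_i+\frac12$. For $m\in\Z^n$, let $x^{(m)}$ be the product of the $x_i^{m_i}$ with $m_i\ge0$ and the $\partial_i^{-m_i}$ with $m_i<0$. Then $\D=\bigoplus_m x^{(m)}\C[h]$. The algebra $\B_{\lambda,\psi}$ is $\Z^n$-graded, so it is non-zero exactly when its degree zero part is. This happens if and only if the polynomials $p_m(h)=x^{(-m)}x^{(m)}$ with $Am=\psi$ have a common zero $u\in\C^n$ satisfying $Au=\lambda$.

Given $u$, let $J=\{i:u_i\in\frac12+\Z\}$, and let $\epsilon_i$ be the sign of $u_i$ for $i\in J$. Put
$$
O(u)=\{u'\in u+\Z^n:\epsilon_iu'_i>0\text{ for all }i\in J\}.
$$
In one variable, $\partial^kx^k=\prod_{j=1}^k(h+j-\frac12)$ and $x^k\partial^k=\prod_{j=1}^k(h-j+\frac12)$. So $p_m(u)\ne0$ if and only if $u+m\in O(u)$. Hence $\lambda\in Z(\psi)$ if and only if $\lambda+\psi\notin A\cdot O(u)$ for some $u$ with $Au=\lambda$.

Let $K$ be the cone generated by the $\epsilon_ia_i$ with $i\in J$ and the $\pm a_i$ with $i\notin J$. Each point of $K$ is a non-negative combination of linearly independent generators, and by unimodularity these are part of a basis of $\X$. So the same vectors generate the monoid $K\cap\X$, and
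$$
A\cdot O(u)=\sigma+(K\cap\X),\qquad\sigma=\tfrac12\sum_{i\in J}\epsilon_ia_i+\sum_{i\notin J}u_ia_i .
$$
The cone $K$ has full dimension. The inward normal $\alpha$ to any facet lies in $\cR$ and satisfies $\pair\alpha\sigma=\frac12n_\alpha$. If $A\cdot O(u)$ contains $\lambda$ but not $\lambda+\psi$, then one of these normals has the required properties.

Conversely, let $\alpha$ be as in the statement. For the indices with $\pair{\alpha}{a_i}\ne0$, choose $u_i\in\pair{\alpha}{a_i}(\frac12+\N)$ so that $\sum\pair{\alpha}{a_i}u_i=\pair\alpha\lambda$. The other columns span $\alpha^\perp$, so the remaining $u_i$ can be chosen to give $Au=\lambda$. Then $\alpha\ge\frac12n_\alpha$ on $A\cdot O(u)$, so this set does not contain $\lambda+\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hyper}]
By Lemmas \ref{lem:hyperZ} and \ref{lem:shift}(ii), the condition in (i) is $\theta$-dominance. So (i) follows from Theorem \ref{thm:main}. For $k\gg0$, Lemma \ref{lem:hyperZ} shows that $\lambda+k\theta\notin Z(-k\theta)$ is equivalent to the condition in (ii). That condition implies the one in (i), so (ii) follows from (i) and Theorem \ref{thm:main}(ii). For (iii), apply (ii) to a chamber whose closure contains $\pr(\lambda)$.
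\end{proof}

\begin{remark}
For $T^*\mathbb P^{n-1}$ and $\theta>0$, exactness holds precisely when $\chi\notin-n-\N$. This set is larger than the one listed in the rank one proposition of \cite[\S5.3]{BK}. For $n=2$ it agrees with \cite{BB}.
\end{remark}

\section{Quiver varieties}

\subsection{}
Let $Q$ be a quiver, possibly with loops, with vertex set $I\sqcup\{\infty\}$. Let $v$ be a dimension vector with positive entries and $v_\infty=1$, so that the arrows at $\infty$ encode the framing \cite{CB1}. Take $V=\operatorname{Rep}(Q,v)$ and $G=\prod_{i\in I}GL(v_i)$. Then $\p=\C^I$, and we extend $\lambda\in\p$ to the vertex $\infty$ by requiring $\lambda\cdot v=0$. Write $(-,-)$ for the symmetrized Euler form and $p(d)=1-\frac12(d,d)$. We take for $\cR$ the vectors $\pm\gamma$, where $\gamma\in\N^I$ is indivisible and $\gamma\le v$.

\begin{thm}\label{thm:quiver}
Assume that $\mu$ is flat. Then \textup{(A1)} and \textup{(A2)} hold. For $\theta$ in a chamber, $\lambda$ is $\theta$-dominant if and only if $\lambda\cdot b\notin-\frac12(b,b')+\N$ for every decomposition $v=b+b'$ into positive roots with $\theta\cdot b<0$.
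\end{thm}

The proof takes up the rest of the section. Points of $\mu^{-1}(\zeta)$, $\zeta\in\p$, are modules over the deformed preprojective algebra $\Pi^\zeta$. We use the following results of Crawley-Boevey \cite[Theorems 1.1, 1.2 and \S4]{CB1}.
\begin{itemize}
\item The map $\mu$ is flat if and only if $p(v)\ge\sum p(b_t)$ for every decomposition $v=\sum b_t$ into non-zero dimension vectors.
\item A $\Pi^\zeta$-module of dimension $d$ exists if and only if $d$ is a sum of positive roots orthogonal to $\zeta$.
\item A simple one exists if and only if $d$ is itself such a root and $p(d)>\sum p(b_t)$ for all proper decompositions into such roots. The simple modules of dimension $d$ then form a family of dimension $2p(d)$, and the fibre of the moment map over $\zeta$ is irreducible.
\end{itemize}
In particular, when $\Pi^0$ has a simple module of dimension $v$, Theorem \ref{thm:quiver} lists exactly the parameters for which $\Sec$ is exact.

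For (A1) see \cite[\S2.1]{BL}. If $v=b+b'$ with $b,b'$ non-zero dimension vectors, then flatness gives
\begin{equation}\label{eq:flat}
-(b,b')=p(v)-p(b)-p(b')+1\ge1 .
\end{equation}
A one-parameter subgroup $\beta$ grades the spaces at the vertices, with $\infty$ in degree zero. Since $|i-j|$ is the number of integers $m$ with $\min(i,j)<m\le\max(i,j)$, we have
\begin{equation}\label{eq:Delta}
\Delta(\beta)=-\frac12\sum_{m\in\Z}(v_{\ge m},v_{<m}),
\end{equation}
where $v_{\ge m}$ and $v_{<m}$ are the dimension vectors of the parts in the indicated degrees. Together with \eqref{eq:flat}, this proves (A2).

\subsection{Slices}
A point $x\in\mu^{-1}(\zeta)\git G$ is a semisimple module $x_\infty\oplus\bigoplus_jx_j^{\oplus n_j}$, where $x_\infty$ is the simple summand that is non-zero at $\infty$. Let $d_\infty$ and $d_j$ be the dimension vectors of the distinct simple summands. The \emph{local quiver} has one vertex for each of them, $p(d_j)$ loops at $j$, and $-(d_i,d_j)$ arrows between $i\ne j$. Its dimension vector is $(1,(n_j))$. The map $m\mapsto\sum m_jd_j$ preserves the bilinear forms. We put $\lambda_x=(\lambda\cdot d_j)_j$, and mark other objects attached to the local quiver with an index $x$.

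\begin{thm}[{\cite{CB2}, \cite{L1}, \cite[\S\S2.1.6, 3.3, 3.4]{BL}}]\label{thm:slice}
Let $\zeta\in\p$, possibly zero, and let $E=\lambda+\C\zeta$ and $x\in\mu^{-1}(\zeta)\git G$.
\begin{enumerate}[(i)]
\item The map $\mu$ is flat along the closed orbit over $x$ if and only if $\mu_x$ is flat.
\item We have $x\in\cV(\B_{E,\psi})$ if and only if $\lambda_x\in Z_x(\psi_x)$.
\end{enumerate}
\end{thm}

Part (i) comes from the classical slice theorem. We explain how (ii) is read off from the cited work. The quantum slice theorem identifies the completion at $x$ of the Rees algebra of $\U_E$ with the completion at $(\zeta,0)$ of the Rees algebra of $\C[E]\otimes\U_{x,\lambda_x}$. No shift of the parameter appears, because both moment maps are symmetrized. The resulting restriction functor on bimodules is exact, respects tensor products, and sends bimodules of semi-invariants to their local counterparts. It therefore sends $\B_{E,\psi}$ to $\C[E]\otimes\B_{x,\lambda_x,\psi_x}$. It kills precisely the bimodules whose associated variety does not contain $x$, and (ii) follows.

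\subsection{Two local computations}
Let $GL(n)$ act on $n\times w$ matrices, $n\ge1$. We call this the \emph{Grassmannian quiver} of type $(n,w)$. Its moment map is flat if and only if $w\ge2n-1$.

\begin{lem}\label{lem:grass}
If $w\ge2n-1$ and $r\ge1$, then
$$
Z(-r)=-Z(r)=\{\tfrac w2+j\ :\ j\in\Z,\ 1-n\le j\le r-1\}.
$$
\end{lem}

\begin{proof}
The Fourier transform, combined with the inverse transpose on $GL(n)$, gives $Z(-r)=-Z(r)$. Choose the matrix entries $x_{ia}$ so that the maximal minors $\det x_J$ have weight $1$. By the Capelli identity, the image of $\sum_J\det x_J\det\partial_J$ in $\U_\lambda$ is the scalar $\prod_{q=0}^{n-1}(\lambda-\frac w2+q)$. This proves that $Z(-1)$ lies in the stated set, and Lemma \ref{lem:shift}(i) extends the inclusion to all $r$.

For $0\le q\le n-1$, let $M_q$ be the Fourier transform of $\C[V]$ in $q$ of the columns. It is the polynomial ring on $w-q\ge n$ vectors and $q<n$ covectors. The first fundamental theorem for $SL(n)$ gives $\Sigma(M_q)=\frac w2-q+\N$. These modules give the opposite inclusion.
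\end{proof}

\begin{lem}\label{lem:adjoint}
Let $g\ge1$. Every irreducible $SL(k)$-module occurs, under the action of $\Phi$, in some $\D(\mathfrak{gl}_k^{\oplus g})$-module.
\end{lem}

\begin{proof}
The universal cover of the regular nilpotent orbit in the first summand is $SL(k)/H$, with $H$ unipotent. Take the global sections of the $D$-module direct image of its structure sheaf. They contain the sections of an equivariant line bundle on $SL(k)/H$, and this bundle is trivial since $H$ has no non-trivial characters. Every irreducible module has a non-zero $H$-fixed vector, so every one occurs in $\C[SL(k)/H]$.
\end{proof}

\subsection{Generic points of a wall}\label{sec:wall}
Let $\gamma\in\N^I$ be indivisible. Call $\zeta\in\gamma^\perp$ \emph{generic} if the only vectors in $\Z^I$ orthogonal to $\zeta$ are the multiples of $\gamma$. When $|I|=1$ this means $\zeta=0$. Let $x$ lie over such a point, and assume $x\ne x_\infty$. Then $d_j=k_j\gamma$ for $j\ne\infty$, so $\gamma$ is a root. The number $w=-(\gamma,d_\infty)$ is positive by \eqref{eq:flat}. There are two cases.

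If $\gamma$ is real, there is only one $j\ne\infty$ and $k_j=1$. Apart from loops at $\infty$, the local quiver is Grassmannian of type $(n,w)$, where $w=2n-(\gamma,v)\ge2n-1$. Note that
\begin{equation}\label{eq:real}
\tfrac w2-n+1=-\tfrac12(\gamma,v-\gamma).
\end{equation}

If $\gamma$ is imaginary, every vertex $j\ne\infty$ carries a loop and is joined to $\infty$.

In both cases the local moment map remains flat when the $n_j$ are decreased. This is clear in the real case. In the imaginary case, the moment map of $GL(n)$ acting on $\mathfrak{gl}_n\oplus\C^n$ is flat for all $n$ \cite{GG}, and adding a summand to a module preserves flatness.

\subsection{Proof of Theorem \ref{thm:quiver}}
We must show that $\lambda$ fails to be $\theta$-dominant if and only if there are a sign $\epsilon$ and a positive root $b\in\N^I$, with $v-b$ a positive root, such that
\begin{equation}\label{eq:bad}
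\epsilon\,\theta\cdot b<0,\qquad\epsilon\,\lambda\cdot b\in-\tfrac12(b,v-b)+\N .
\end{equation}
Let $\psi$ be a large multiple of $\theta$. There are finitely many local quivers, so we may assume that the first part of Lemma \ref{lem:shift}(ii) applies to each $\psi_x$.

Suppose that $\lambda$ is not dominant. By Theorem \ref{thm:main}(i) and \eqref{eq:hyperplane}, there are $\gamma$ and $\epsilon$ with $\epsilon\,\theta\cdot\gamma<0$ and $\lambda+\gamma^\perp\subset Z(\psi)$. Let $\zeta\in\gamma^\perp$ be generic. Lemma \ref{lem:line} gives a point $x\in\cV(\B_{\lambda+\C\zeta,\psi})$ over $\zeta$; if $\zeta=0$, take $x=0$. By Theorem \ref{thm:slice}, $\lambda_x\in Z_x(\psi_x)$. In particular $x\ne x_\infty$. If $\gamma$ is real, then Lemma \ref{lem:grass} and \eqref{eq:real} give \eqref{eq:bad} with $b=\gamma$.

If $\gamma$ is imaginary, we apply Theorem \ref{thm:MN2} to the local quiver, with the norm $\|\beta\|^2=\sum k_j\tr\beta_j^2$. Let $z$ be an unstable representation of the doubled local quiver. Up to sign, its optimal subgroup maximizes
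$$
\textstyle\sum_jk_j\tr\beta_j\,\big/\,\|\beta\|
$$
over the gradings for which all $z_{\le a}$ are subrepresentations, or over those for which all $z_{\ge a}$ are, according to the sign of $\theta\cdot\gamma$. Duality exchanges the two cases, so consider the first. The subrepresentation $z'$ generated at $\infty$ lies in $z_{\le0}$. Let $m_j$ be its codimension at $j$. By the Cauchy--Schwarz inequality the ratio is at most $(\sum k_jm_j)^{1/2}$, with equality exactly when $\beta$ is a positive multiple of a projection with kernel $z'$. So every Kirwan--Ness subgroup is $\epsilon$ times a projection, of some rank $(m_j)$. Theorem \ref{thm:MN2} and \eqref{eq:Delta} now give \eqref{eq:bad} with $b=\sum m_jd_j$. This is a root, being a positive multiple of an imaginary root.

In either case $v-b$ is the dimension vector of a summand $x'$ of $x$. By \S\ref{sec:wall} and Theorem \ref{thm:slice}(i), the moment map for $v-b$ is flat, hence open, near $x'$. Its image therefore contains a central point $\zeta'$ that is orthogonal to no dimension vector strictly between $0$ and $v-b$. The modules over $\zeta'$ are simple, so $v-b$ is a root.

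Conversely, let $b=k\gamma$ satisfy \eqref{eq:bad}, with $\gamma$ indivisible, and let $\zeta\in\gamma^\perp$ be generic. There exist a semisimple $\Pi^\zeta$-module $x'$ of dimension $v-b$ and a simple module $y$ of dimension $\gamma$. Put $x=x'\oplus y^{\oplus k}$. It suffices to show that $\lambda_x\in Z_x(\psi_x)$. Indeed, Theorem \ref{thm:slice} and Lemma \ref{lem:line} then give $\lambda\in Z(\psi)$, so that $\lambda$ is not dominant. If $\gamma$ is real, then $k=1$, and Lemma \ref{lem:grass} and \eqref{eq:real} apply.

If $\gamma$ is imaginary, there are infinitely many choices for $y$, and we take one that is not a summand of $x'$. Then
$$
G_x=GL(k)\times G',\qquad V_x=V_1\oplus\mathfrak{gl}_k^{\oplus p(\gamma)}\oplus V',
$$
where $(G',V')$ belongs to the local quiver of $x'$ and $\dim V_1=-(b,v-b)$. Orient the arrows so that the identity matrix $1_k\in\mathfrak{gl}_k$ has weight $\epsilon$ on the coordinates of $V_1$. Then $\Phi(1_k)$ acts on polynomials of degree $j$ on $V_1$ by $\epsilon(\frac12\dim V_1+j)$. By \eqref{eq:bad}, this equals $\lambda\cdot b$ for some $j\ge0$. Choose an irreducible $\mathfrak{sl}_k\oplus\g'$-submodule $W\otimes W'$ in that degree.

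Lemma \ref{lem:adjoint} gives a $\D(\mathfrak{gl}_k^{\oplus p(\gamma)})$-module $N$ containing $W^*$. The element $\Phi(1_k)$ acts on $N$ by zero. The moment map of $(G',V')$ is flat, so $\D(V')$ is free over $U(\g')$. Induction therefore gives a $\D(V')$-module $N'$ containing $(W')^*\otimes\lambda_x|_{\g'}$. Consequently $\C[V_1]\otimes N\otimes N'$ contains a non-zero vector on which $\g_x$ acts by $\lambda_x$. It generates a quotient $M$ of $\LL_{x,\lambda_x}$. The eigenvalues of $\epsilon\Phi(1_k)$ on $M$ are positive, whereas $\epsilon(\lambda+\psi)\cdot b<0$. Hence $M[\lambda_x+\psi_x]=0$, and $\lambda_x\in Z_x(\psi_x)$. \qed

\section{The symplectic reflection algebras associated to wreath products}

\subsection{}
Let $\Gamma\subset SL_2(\C)$ be a non-trivial finite group. Let $I$ be the vertex set of its McKay graph, with extending vertex $0$ and minimal imaginary root $\delta$. Join $\infty$ to $0$ by one arrow and take $v=e_\infty+n\delta$. The moment map is flat \cite{GG} and $Y_0=\C^{2n}/\Gamma_n$. For $n\ge2$ there is an affine linear bijection $(c,k)\mapsto\lambda$ such that $eH_{c,k}(\Gamma_n)e\simeq\U_\lambda$ \cite{EGGO,L1}. For $n=1$ the algebras $\U_\lambda$ are again the spherical subalgebras, and one parameter is redundant.

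For $0\le m\le n-1$, let $r_m=\lfloor\sqrt{n+m^2/4}-m/2\rfloor$, the largest integer $r$ with $r(r+m)\le n$. Let $\cH_n\subset\p$ be the union of the hyperplanes
\begin{align}
\lambda\cdot\delta&=\tfrac12-\tfrac Nm, && 1\le N<m\le n,\label{eq:E}\\
\lambda\cdot\gamma&=\tfrac m2-N, && -r_m<N<r_m+m .\label{eq:H}
\end{align}
Here $N$ and $m$ are integers, and in \eqref{eq:H} the vector $\gamma\in\N^I$ runs over the positive real roots with $m:=\gamma_0\le n-1$. Note that $\cH_{n-1}\subset\cH_n$.

\begin{thm}\label{thm:SRA}
For $n\ge2$, the algebra $\U_\lambda$ has infinite global dimension if and only if $\lambda\in\cH_n$, and $\cH_n$ corresponds to the union of Etingof's hyperplanes.
\end{thm}

By \cite[Theorem 5.5]{E}, whose proof is due to Bezrukavnikov, a parameter is aspherical exactly when the spherical subalgebra has infinite global dimension. The conjecture was already known for $n=1$ and for $\Gamma=1$; see \cite[\S5.2]{E}. So Theorem \ref{thm:introSRA} follows from Theorems \ref{thm:SRA} and \ref{thm:main}.

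\subsection{Traces}
For an algebra $R$, write $HH_0(R)=R/[R,R]$. The fibre of the $\C[\p]$-module $HH_0(\U_\p)$ at $\nu$ is $HH_0(\U_\nu)$.

\begin{lem}\label{lem:free}
For the wreath product quivers, $HH_0(\U_\p)$ is a free $\C[\p]$-module of finite rank.
\end{lem}

\begin{proof}
Let $h$ be the dimension of $\C[Y_0]/\{\C[Y_0],\C[Y_0]\}$. Etingof and Schedler \cite{ES} proved Alev's conjecture that $h=\dim HH_0(\D(\C^n)^{\Gamma_n})$, which is finite. The quotient of $\gr\U_\p$ by the ideal generated by $\p^*$ is $\C[Y_0]$, and commutators lift Poisson brackets. By induction on degree, $HH_0(\U_\p)$ is generated by $h$ elements.

For very general parameters, $H_{c,k}(\Gamma_n)$ is simple \cite[Theorem 1.4.2]{L2}, hence Morita equivalent to its spherical subalgebra. Its Hochschild homology then has the same dimension as that of $\D(\C^n)\rtimes\Gamma_n$, by \cite[Theorem 1.8]{EG} and the duality between homology and cohomology. So the generic rank of $HH_0(\U_\p)$ is $h$, and the $h$ generators are a basis.
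\end{proof}

The next proposition applies to any pair $(G,V)$ satisfying (A1) and (A2). The map $\tau$ in its proof is a Hattori--Stallings trace.

\begin{prop}\label{prop:trace}
Assume that $HH_0(\U_\p)$ is free of finite rank. Let $\theta$ lie in a chamber, let $\lambda$ be $\theta$-dominant, and let $\psi$ be a large multiple of $\theta$. If $\B_{\lambda+\psi,-\psi}$ is non-zero and finite dimensional, then $\lambda+\psi+\alpha^\perp\subset Z(-\psi)$ for some $\alpha\in\cR$.
\end{prop}

\begin{proof}
Let $J$ be the kernel of $\C[\p]\to\B_{\p,\psi}$. By generic freeness, $Z(\psi)$ contains a dense open subset of each component of the zero set of $J$. By Lemma \ref{lem:shift}(ii) and Theorem \ref{thm:main}(i), $Z(\psi)$ lies in a countable union of hyperplanes that avoid $\lambda$. Each component lies in one of these hyperplanes. So there is an $f\in J$ with $f(\lambda)\ne0$. Write $f=\sum b_ia_i$ in $\U_\p$, with $a_i\in\D^\psi$ and $b_i\in\D^{-\psi}$.

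Define $\tau:\U_\p\to\U_\p$ by $\tau(u)=\sum a_iub_i$. It is semilinear over $\C[\p]$ with respect to translation by $\psi$, so it induces maps $\U_\nu\to\U_{\nu+\psi}$. Modulo commutators we have
$$
\tau(fuu')=\sum_{i,j}(a_iub_j)(a_ju'b_i)\equiv\sum_{i,j}(a_ju'b_i)(a_iub_j)=\tau(fu'u).
$$
Over the open set $\Omega=\{f\ne0\}$ we thus obtain a morphism between vector bundles of the same rank,
$$
\tau_\nu:HH_0(\U_\nu)\longrightarrow HH_0(\U_{\nu+\psi}).
$$
The image of $\tau_\nu$ lies in the image of $\D^\psi\D^{-\psi}$. The two images are equal, since for $a\in\D^\psi$ and $b\in\D^{-\psi}$ we have
$$
\tau_\nu(ba)=\sum_i(a_ib)(ab_i)\equiv afb=f(\nu)\,ab .
$$
Hence the cokernel of $\tau_\nu$ is $HH_0(\B_{\nu+\psi,-\psi})$.

A non-zero finite dimensional algebra has a non-zero trace, namely that of its regular representation. So $\det\tau$ vanishes at $\lambda$. Let $W\subset\Omega$ be a component of its zero set passing through $\lambda$. Then $W$ has codimension at most one, and $W+\psi\subset Z(-\psi)$.

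For $\nu\in W$ there is a simple $M$ such that $\Sigma(M)$ contains $\nu+\psi$ but not $\nu$. By Proposition \ref{prop:cone}(iii) the cone $K(M)$ has a facet, so $\pair\alpha\nu\in\Q$ for some $\alpha\in\cR$. Thus $W$ is covered by countably many hyperplanes parallel to walls, and $W=\Omega\cap(\lambda+\alpha^\perp)$ for some $\alpha$. To finish, apply Lemma \ref{lem:line} to the lines through $\lambda+\psi$ with direction in $\alpha^\perp$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:SRA}}
We need the known case of the symmetric groups. Consider the framed Jordan quiver, that is, $GL(l)$ acting on $\mathfrak{gl}_l\oplus\C^l$. Its algebra $\U_s$ has infinite global dimension if and only if $s=\frac12-\frac Nm$ with $1\le N<m\le l$; see \cite{BE} and \cite[Theorem 1.1]{L4}.

We show by induction on $n\ge1$ that $\U_\lambda$ has finite global dimension for $\lambda\notin\cH_n$. Choose a chamber $C$ with $\pr(\lambda)\in\overline C$, a character $\theta\in C$, and a large multiple $\psi$ of $\theta$. By Theorem \ref{thm:main}(ii), it suffices to prove that $\B=\B_{\lambda+\psi,-\psi}$ is zero.

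The points $\pr(\lambda)$ and $\pr(\lambda+\psi)$ also lie in the closed chamber of $\theta$ for each wreath product quiver with $n'<n$. After pairing with $\delta$, the same is true for each Jordan quiver with $l\le n$. The algebras attached to $\lambda$, respectively $\lambda\cdot\delta$, for these quivers have finite global dimension, by induction and by \eqref{eq:E}. So Theorem \ref{thm:main}(ii) gives
\begin{equation}\label{eq:induct}
\lambda+\psi\notin Z_{n'}(-\psi)\quad(n'<n),\qquad
(\lambda+\psi)\cdot\delta\notin Z_{\mathrm{Jordan},\,l}(-\psi\cdot\delta)\quad(l\le n).
\end{equation}

\subsection*{Claim 1} The algebra $\B$ is finite dimensional.

The simple $\Pi^0$-modules of dimension at most $v$ are the vertex simples and modules of dimension $\delta$. Hence the local quiver at a point $x\ne0$ of $Y_0$ is a product of a wreath product quiver with $n'<n$ (trivial if $n'=0$) and Jordan quivers with $l\le n$. By \eqref{eq:induct} and Theorem \ref{thm:slice}, $x\notin\cV(\B)$. So $\gr\B$ is supported at the origin.

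\subsection*{Claim 2} The set $Z(-\psi)$ contains no hyperplane $\lambda+\psi+\gamma^\perp$ with $\gamma\in\cR$.

Suppose that it does, with $\gamma$ positive. Take a generic $\zeta\in\gamma^\perp$, which is non-zero because $|I|\ge2$. Lemma \ref{lem:line} and Theorem \ref{thm:slice} give a point $x$ over $\zeta$ with $\lambda_x+\psi_x\in Z_x(-\psi_x)$. By \S\ref{sec:wall}, $\gamma$ is a root.

If $\gamma=\delta$, then every $d_j$ with $j\ne\infty$ equals $\delta$, since $p(k\delta)=1$ for all $k\ge1$. Also $(\delta,\delta)=0$ and $(\delta,d_\infty)=-1$. So the local quiver is a product of Jordan quivers, contradicting \eqref{eq:induct}.

If $\gamma$ is real, put $m=\gamma_0=-(\gamma,v)$. The local quiver is Grassmannian of type $(r,w)$, with $r\ge1$ and $w=2r+m$. As $v-r\gamma$ is a root,
$$
0\le p(v-r\gamma)=n-r(r+m).
$$
Therefore $m\le n-1$ and $r\le r_m$. Let $\epsilon$ be the sign of $\psi\cdot\gamma$. Lemma \ref{lem:grass} gives $\epsilon\,\lambda\cdot\gamma\in\frac w2-1-\N$, and this number is non-negative because $\pr(\lambda)\in\overline C$. So $\lambda\cdot\gamma\in\frac m2+\Z$ and $|\lambda\cdot\gamma|<r_m+\frac m2$. This places $\lambda$ on one of the hyperplanes \eqref{eq:H}, a contradiction.

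\subsection*{End of the proof}
The two claims, Lemma \ref{lem:free} and Proposition \ref{prop:trace} show that $\B=0$. This completes the induction. Hence the aspherical locus is contained in $\cH_n$.

Etingof uses coordinates $(\eta,k)$, where $\eta\in\C^I$ is a linear function of $c$ with $\eta\cdot\delta=1$. His hyperplanes are $km+N=0$ for $1\le N<m\le n$, and
$$
\eta\cdot\alpha+km+N=0,\qquad|m|\le n-1,\quad0\le N\le\sqrt{n+\tfrac{m^2}4}+\tfrac m2-1,
$$
where $\alpha$ is a root of the finite root system. The substitution $\lambda=\eta+(k-\frac12)e_0$ turns \eqref{eq:E} into the first family. For $\gamma=\alpha+m\delta$ it turns \eqref{eq:H} into $\eta\cdot\alpha+km+N=0$. The values $0\le N<r_m+m$ give his hyperplanes indexed by $(\alpha,m,N)$, and the values $-r_m<N\le0$ give those indexed by $(-\alpha,-m,-N)$. So his list and $\cH_n$ consist of the same number of hyperplanes.

By \cite[Theorem 5.4]{E}, all of his hyperplanes are aspherical. The bijection $(c,k)\mapsto\lambda$ therefore carries them into $\cH_n$, and by the count it carries their union onto $\cH_n$. Thus both unions coincide with the aspherical locus. \qed

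\end{document}
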